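\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\bW}{\mathbf W}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
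\numberwithin{equation}{section}

\begin{document}

\title[Sampling and counting $H$-free graphs]{Sampling and counting $H$-free graphs\\ throughout the critical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jenssen, Perkins, Potukuchi and Simkin asked whether $G(n,p)$, conditioned to contain no copy of a fixed graph $H$, can be sampled efficiently when $p=\Theta(n^{-1/m_2(H)})$. For non-bipartite $H$ this is the range in which global structure appears through a phase transition.

We give sampling algorithms that cover the whole of this range, phase transitions included, together with algorithms that approximate the probability of $H$-freeness to any inverse-polynomial relative error. They run in polynomial time when $H$ is any clique or any cycle, and in quasi-polynomial time for every strictly $2$-balanced $H$. The running time is polynomial whenever the maximizers of the associated variational problem are step graphons. Neither the algorithms nor their analysis require a solution of that problem.
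\end{abstract}

\maketitle

\section{Introduction}

Fix a graph $H$ that contains a cycle, and let $\cG$ be the family of $H$-free graphs on the vertex set $[n]$. Write $\mu_p$ for the law of $G(n,p)$ and $\mu_{\cG,p}$ for this law conditioned on $\cG$. The probability $\mu_p(\cG)$ and the measure $\mu_{\cG,p}$ are classical objects of probabilistic combinatorics. With $\lam=p/(1-p)$ they are described by the partition function $Z(\lam)=\sum_{G\in\cG}\lam^{|G|}$:
\[
\mu_p(\cG)=(1+\lam)^{-\binom n2}Z(\lam),\qquad \mu_{\cG,p}(G)=\lam^{|G|}/Z(\lam).
\]
We assume throughout that $H$ is \emph{strictly $2$-balanced}. This means that, among subgraphs $F\subseteq H$ with at least three vertices, the ratio $(e(F)-1)/(v(F)-2)$ attains its maximum $m_2=m_2(H)$ only at $F=H$. Cliques and cycles are examples.

For $p\ll n^{-1/m_2}$ the asymptotics of $\log\mu_p(\cG)$ follow from Janson's inequality~\cite{JLR}. For $p\gg n^{-1/m_2}$ they are governed by the Tur\'an problem for $H$~\cite{Luc,BMS,ST}. The \emph{critical regime} $p=\Theta(n^{-1/m_2})$ has been studied only recently. After partial results in~\cite{JPPSlower,JPPSbp}, Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPSrs} and, independently, Kwan and Pham~\cite{KP} proved that for every $c>0$
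\begin{equation}\label{eqBethe}
\log Z(cn^{-1/m_2})=\Big(\max_W\cB_c(W)+o(1)\Big)n^{2-1/m_2},
\end{equation}
where $W$ ranges over graphons with values in $[0,c]$ and
\[
\cB_c(W)=\frac12\iint W\Big(1-\log\frac Wc\Big)-\frac{t(H,W)}{\aut(H)} .
\]
If $H$ is not bipartite, then at least one phase transition occurs as $c$ varies~\cite{JPPSbp}. For triangles there is exactly one, at $c\approx4.341$~\cite{KP}. For general $H$ the phases are not known.

Formula~\eqref{eqBethe} determines $\mu_p(\cG)$ up to a factor $\exp(o(n^2p))$, which is far too coarse for sampling. The algorithmic problem was raised in~\cite{JPPS}. That paper samples triangle-free graphs in polynomial time for $p\le c/\sqrt n$ with $c<1/\sqrt2$, and by a different method for $p\ge C/\sqrt n$ with $C$ large, where the Glauber dynamics is shown to be slow. Its Question~1 asks whether, for non-bipartite $H$, efficient sampling is possible in the critical regime. Our results address this question at every critical density.

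We say that $\mu_{\cG,p}$ can be \emph{sampled and counted with error $\eps$} in a given time if there are randomized algorithms with that running time which
\begin{enumerate}
\item produce a graph whose law is within total variation distance $\eps$ of $\mu_{\cG,p}$;
\item produce a number that, with probability at least $2/3$, is within a factor $e^{\pm\eps}$ of $\mu_p(\cG)$.
\end{enumerate}

\begin{theorem}\label{thmGeneral}
Let $H$ be strictly $2$-balanced and fix $C,A>0$. For every $p\le Cn^{-1/m_2}$, the measure $\mu_{\cG,p}$ can be sampled and counted with error $n^{-A}$ in time $\exp((\log n)^{O(1)})$.
\end{theorem}

\begin{theorem}\label{thmCliques}
Let $H$ be a clique or a cycle and fix $A>0$. For every $p=\Theta(n^{-1/m_2})$, the measure $\mu_{\cG,p}$ can be sampled and counted with error $n^{-A}$ in time $n^{O(1)}$.
\end{theorem}

The second theorem comes from a criterion that applies to every $H$. A \emph{step graphon} is one with finitely many blocks, up to a null set.

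\begin{theorem}\label{thmStep}
Let $H$ be strictly $2$-balanced and fix $A>0$. Let $\Sigma\subset(0,\infty)$ be compact, and suppose that for each $c\in\Sigma$ every maximizer of $\cB_c$ is a step graphon. If $pn^{1/m_2}$ is within $o(1)$ of $\Sigma$, then $\mu_{\cG,p}$ can be sampled and counted with error $n^{-A}$ in time $n^{O(1)}$.
\end{theorem}

The maximizers need not be unique or non-degenerate, so the theorems hold at the transition points themselves. We point out three limitations. For general $H$ the time we obtain is quasi-polynomial and not polynomial. Graphs that are not strictly $2$-balanced are not treated. Finally, the exponents are very large and depend on $A$ as well as on $H$ and the range of $p$, so we do not claim a fully polynomial scheme.

\subsection{Techniques}

We write $\mu_{\cG,p}$ as a mixture of measures that each have a single phase, and then sample first the component and next the graph. There are four ingredients.

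First, we attach to a sample $G$ an explicit matrix $\pi(G)$ that nearly satisfies the Belief Propagation equations of~\cite{JPPSbp,JPPSrs} in every entry. The proof is a moment argument in the style of Chatterjee's derivation of mean-field equations by Stein's method~\cite{Cha}.

Second, a bounded number of rounds of noisy degree queries finds a partition of the vertices on which $\pi(G)$ is nearly a block matrix. Conditioning on the answers confines the measure in all of its unstable directions. Gaussian auxiliary variables have been used to remove a few troublesome directions in~\cite{KLR,NP}. Here the number of such directions is of order $n$, so we cannot enumerate the auxiliary variables.

Third, we expand the conditioned measures to all orders in a negative power of $n$. As in the loop-equation method for random matrices~\cite{BG}, we feed a rough concentration estimate into exact identities. The expansion shows that simulated annealing works, without a spectral gap; compare the use of weak Poincar\'e inequalities in~\cite{HMRW}. It also shows that the log-weight of a component is, up to a tiny error, a symmetric holomorphic function of the auxiliary variables. After truncating its Taylor series, as in~\cite{Bar}, it depends on polylogarithmically many power sums. Dynamic programming over these, similar to the moment matching in~\cite{DP}, gives Theorem~\ref{thmGeneral}.

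Fourth, a bounded number of power sums is enough if the rows of $\pi(G)$ form a bounded number of very small clusters. Near a step graphon we deduce this from Ax's theorem on the transcendence of exponentials~\cite{Ax}. For cliques and odd cycles we show that maximizers are step graphons by continuing a Zykov-type symmetrization inequality to complex rows.

\subsection{Open questions}

By Theorem~\ref{thmStep}, a positive answer to the following would give polynomial time for all strictly $2$-balanced graphs.

\begin{question}
Is every maximizer of $\cB_c$ a step graphon, for every $H$ and $c$?
\end{question}

Our expansion is carried out to a fixed order, which is why the exponent depends on $A$.

\begin{question}
Can error $\eps$ be achieved in time polynomial in $n$ and $1/\eps$?
\end{question}

\subsection{Organization}

Section~\ref{secPrelim} fixes notation and proves the combinatorial estimates. Section~\ref{secBP} derives the Belief Propagation equations. Section~\ref{secOverview} describes the algorithm and deduces Theorem~\ref{thmGeneral} from statements proved in Sections~\ref{secLocal} and~\ref{secFrame}. Section~\ref{secPoly} proves Theorems~\ref{thmStep} and~\ref{thmCliques}.

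\section{Preliminaries}\label{secPrelim}

\subsection{Notation}

Let $H$ have $h$ vertices and $k$ edges. Then $m_2=(k-1)/(h-2)>1$, and $H$ has minimum degree at least two. Put
\[
q=n^{-1/m_2},\qquad d=nq,\qquad \lam=cq ,
\]
where $c=c(n)\le C_0$ for a constant $C_0\ge1$. We may assume $c\ge n^{-A-2}$, since otherwise the empty graph and the estimate $1$ are good enough.

A \emph{pair} is an element of $\binom{[n]}2$, a graph is a set of pairs, and a \emph{copy} is a graph isomorphic to $H$. Note that $n^{h-2}q^{k-1}=1$. Each pair lies in $O(q^{1-k})$ copies. By strict balance we can fix $\gamma>0$ so that $\theta=n^{-\gamma}$ satisfies $\max(q,1/d)\le\theta^4$ and
\begin{equation}\label{eqCodeg}
\text{any $j$ pairs, $2\le j\le k-1$, lie in at most $\theta^3q^{j-k}$ copies.}
\end{equation}

All estimates are for large $n$ and are uniform over the objects they mention. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\omega(1)}$. A set $S$ of pairs is \emph{small} if $|S|=o(\log n)$, so that $O(1)^{|S|}\le n^{o(1)}$. In any one argument the bound $o(\log n)$ is enlarged only a bounded number of times.

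An \emph{array} $z$ is a vector indexed by pairs, also viewed as a symmetric matrix with zero diagonal. Products, exponentials and logarithms of arrays are entrywise, and $z^S=\prod_{e\in S}z_e$. We write
\[
\langle z,z'\rangle_v=\frac1n\sum_uz_{uv}z'_{uv},\qquad \langle z,z'\rangle=\frac1n\sum_v\langle z,z'\rangle_v ,
\]
with corresponding norms $\|z\|_v$ and $\|z\|_2$. The cut norm is $\|z\|_\square=\max_{X,Y}n^{-2}|z(X\times Y)|$, and $\|z\|_\square\le\|z\|_\op/n$. We use the weak regularity lemma and the counting lemma for bounded matrices; see~\cite{FK,Lov}.

Let $(X_i)_{i\in V(H)}$ be independent uniform elements of $[n]$ and define
\[
D_{uv}(z)=\frac1{\aut(H)}\sum_{(a,b):\,ab\in E(H)}\E\Big[\prod_{ij\in E(H)\setminus\{ab\}}z_{X_iX_j}\ \Big|\ X_a=u,\ X_b=v\Big].
\]
The polynomial $D_e$ has nonnegative coefficients with sum $O(1)$, and the monomials containing a given variable have total coefficient $O(1/n)$. Apart from terms of total coefficient $O(1/n)$, it equals $q^{k-1}\sum_{F\ni e}z^{F\setminus e}$, summed over copies $F$. We put $D_S=\sum_{e\in S}D_e$ and write $D'(z)$ for the derivative.

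For a graph $G$ let $x_e=\mathbf 1_{e\in G}$ and $\xi=x/q$. Let $I_S(G)$ be the indicator that $S\cap G=\emptyset$ and that $G\cup S$ contains no copy meeting $S$. Write $I_e=I_{\{e\}}$. Note that $I_S$ differs from $I^S=\prod_{e\in S}I_e$.

\subsection{Sparse random graphs}

\begin{lemma}\label{lemSparse}
There is a constant $L_0$ such that the following hold w.o.p.\ whenever $G$ is stochastically dominated by $G(n,O(q))$.
\begin{enumerate}
\item The matrix $\sA=\xi/n$ has row sums $O(1)$, and its $L_0$th power has entries $O(1/n)$.
\item For a given small $T$, at most $n^{o(1)}/q$ pairs $f$ have $I_f(G)\ne I_f(G\cup T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We bound increasing quantities, so let $G=G(n,Cq)$. Write $\sA=\frac Cn\mathbf 1\mathbf 1^{\mathsf T}+\sA'$. By the Chernoff and matrix Bernstein inequalities, w.o.p.\ $\sA'$ has absolute row sums $O(1)$ and $\|\sA'\|_\op\le d^{-1/3}$. Choose $L_0$ with $d^{L_0/3}\ge n$. Then every term in the expansion of $\sA^{L_0}$ has entries $O(1/n)$.

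For (2), let $X$ count the $(F,f)$ such that the copy $F$ meets $T$, $f\in F$, and $F\setminus f\subseteq G\cup T$. By~\eqref{eqCodeg}, the mean of $X$ is at most $q^{-1}\polylog n$, even conditionally on the presence of any bounded set of pairs. So $\E X^m\le(q^{-1}\polylog n)^m$ for each fixed $m$. The count in (2) is at most $X+|T|$.
\end{proof}

\subsection{Expanding indicators}

A function $R$ of a graph is \emph{negligible} if $\E\max_{G\subseteq\Gamma}|R(G)|=n^{-\omega(1)}$ for $\Gamma\sim G(n,Cq)$ and every fixed $C$. For a multilinear polynomial $P=\sum_Sc_S\xi^S$ put $P^+=\sum_S|c_S|\xi^S$. We call $P$ \emph{tame} if its degree is $o(\log n)$, if $\sum|c_S|\le n^{o(1)}$, and if $P^+$ is at most $n^{O(1)}$ plus a negligible function. For a power series, $\|\cdot\|_{[\rho]}$ is the sum of the absolute values of its coefficients, those of degree $j$ being weighted by $\rho^j$.

Let $R$ be a small set of pairs, covering the vertex set $V(R)$. An \emph{$R$-link} is either a single pair of $R$, or a nonempty set $F\setminus R'$ where $F$ is a copy and $\emptyset\ne R'\subseteq F\cap R$. If $F$ contains $e\in R$ and has no third vertex in $V(R)$, we call the link $F\setminus e$ \emph{clean at $e$}. Its other $h-2$ vertices are \emph{outer}.

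\begin{lemma}\label{lemLinks}
Let $S\subseteq R$ be small. Let $\cL$ be a family of $R$-links whose clean members are exactly the links that are clean at pairs of $S$. Then
\[
\prod_{L\in\cL}(1-x^L)=P_{R,S}(\xi)+\theta^3P(\xi)+\text{negligible},
\]
where $P_{R,S}$ and $P$ are tame and all terms involve only pairs occurring in $\cL$. The polynomial $P_{R,S}$ does not depend on $\cL$, its monomials are $H$-free, and for every fixed $\rho$
\begin{equation}\label{eqExp}
\big\|P_{R,S}-e^{-D_S}\big\|_{[\rho]}\le\theta^3n^{o(1)} .
\end{equation}
\end{lemma}

\begin{proof}
Write the product as $\sum_Tb_Tx^T$. Here $T$ ranges over unions of members of $\cL$, and $|b_T|\le2^{|T|}$ by M\"obius inversion. Call $T$ \emph{clean} if it is a union of clean links $L_1,\dots,L_j\in\cL$ with disjoint sets of outer vertices.

Suppose that $T$ is clean and that a copy $F\subseteq R\cup T$ uses $t\ge1$ outer vertices of $L_i$. By balance, at most $m_2t$ edges of $F$ meet these vertices. Deleting the vertices therefore leaves at least $k-m_2t=1+m_2(h-t-2)$ edges on $h-t$ vertices. Strict balance forces $t=h-2$, and then $F$ is $L_i$ together with the pair at which it is clean. Hence $T$ is $H$-free and contains no links other than $L_1,\dots,L_j$. In particular $b_T=(-1)^j$.

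Fix $\rho$, give $T$ the weight $(\rho q)^{|T|}$, and consider only $|T|\le\log^2n$. The clean links have total weight $O(|R|)$, so the clean unions have total weight $e^{O(|R|)}\le n^{o(1)}$. Any other union is obtained from a maximal clean union inside it by adding one or more links, each contributing a new pair. Let $T_0$ be the union so far. Suppose that the next link comes from a copy $F$ with $i$ pairs in $R\cup T_0$, so that it adds at least $\max(k-i,1)$ pairs. We sum the factor gained by the weight over all choices of this link. For $2\le i\le k-1$ the sum is at most $\theta^3\polylog n$, by~\eqref{eqCodeg}. For $i=k$, and for single pairs of $R$, it is at most $q\polylog n$. For $i=1$, maximality implies that $F$ has a third vertex in $V(R\cup T_0)$, and the sum is at most $n^{-1}\polylog n$. So the unions that are not clean have total weight at most $\theta^3n^{o(1)}$.

These bounds hold for every fixed $\rho$. We can therefore choose $m=o(\log n)$ so that, for every fixed $\rho$, the unions with $m<|T|\le\log^2n$ have total weight $n^{-\omega(1)}$. Let $P_{R,S}$ and $\theta^3P$ be the sums of $b_Tx^T$ over the clean unions and the other unions of size at most $m$, respectively. Their sum equals the product unless $G$ contains a union with size in $(m,m+k]$, and this has probability $n^{-\omega(1)}$. For fixed $j$,
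\[
\Big(\sum_{|T|\le m}|b_T|x^T\Big)^j\le\sum_{T\text{ a union},\ |T|\le jm}3^{j|T|}x^T ,
\]
and the right side has mean at most $n^{o(1)}$. Thus both polynomials are tame and the error is negligible.

Finally, the term $(-D_S)^j/j!$ of $e^{-D_S}$ is a sum over $j$ maps $V(H)\to[n]$, each rooted at a pair of $S$. All but a fraction $O(j(j+|R|)/n)$ of the choices give a clean union, and these choices reproduce the coefficients $b_T$ found above. Summing over $j$ gives~\eqref{eqExp}.
\end{proof}

Taking $R=S$, the lemma applies to $I^S$, and also to $I_S$ when $S$ is $H$-free. Therefore
\begin{equation}\label{eqIS}
I^S\text{ and (for $H$-free $S$) }I_S\text{ have the form }P_{S,S}+\theta^3\cdot\text{tame}+\text{negligible}.
\end{equation}

\section{The Belief Propagation equations}\label{secBP}

Consider a measure $\nu(G)\propto q^{|G|}e^{-U(G)}$ on $\cG$, where $U$ is defined on all graphs, and put $a_e(G)=e^{U(G\setminus e)-U(G\cup e)}$. We call $\nu$ \emph{regular} if $a_e=O(1)$ and if changing one pair of $G$ changes $\log a_e$ by at most $\theta^3$. A regular measure is dominated by $G(n,O(q))$. The measure $\mu_{\cG,p}$ is regular, with $a_e=c$. Writing $a_S(G)=e^{U(G)-U(G\cup S)}$, a change of variables gives
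\begin{equation}\label{eqGNZ}
\E\big[\xi^S\Phi(G)\big]=\E\big[I_S\,a_S\,\Phi(G\cup S)\big]
\end{equation}
for every function $\Phi$. We define two random arrays by
\[
r_e=a_eI_e,\qquad \pi_e=a_e\exp(-D_e(r)).
\]

\begin{prop}\label{propBP}
Let $\nu$ be regular and let $V\subseteq[n]$ be fixed. Then w.o.p.
\begin{enumerate}
\item $\|D(r)-D(\pi)\|_\infty\le\theta$, and so $\pi=a\exp(-D(\pi)+O(\theta))$;
\item $\big|\frac1n\sum_{u\in V}(\xi-\pi)_{uv}\big|\le\theta$ for all $v$;
\item $\|\xi-\pi\|_\op=o(n)$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a function $\Phi$ \emph{slow} if $|\Phi|\le n^{O(1)}$ always, and if for each small $T$ we have w.o.p.
\[
|\Phi(G)|\le n^{o(1)},\qquad|\Phi(G\cup T)-\Phi(G)|\le\theta^3n^{o(1)} .
\]
By regularity and Lemma~\ref{lemSparse}(2), the functions $D_e(r)$, $\pi_e$, $D_e(\pi)$ and $a^S$ (for small $S$) are slow.

Let $\Phi$ and $Y$ be slow, fix an even $m$, and let $\Delta$ stand for any bound of the form $\theta^3n^{o(1)}\E(|Y|+\theta^3)^{m-2}$. Applying~\eqref{eqGNZ} to each monomial shows that $\theta^3\E|P\Phi Y^{m-1}|\le\Delta$ for tame $P$. Now let $S$ be small and $H$-free, and apply~\eqref{eqGNZ} to $\xi^S\Phi Y^{m-1}$. On the right side we may replace $G\cup S$ by $G$, then $a_S$ by $a^S$, and then, using~\eqref{eqIS}, $I_S$ by $I^S$. Each step costs at most $\Delta$. Hence
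\begin{equation}\label{eqStepOne}
\big|\E[(\xi^S-r^S)\Phi Y^{m-1}]\big|\le\Delta .
\end{equation}
Next let $S$ be any small set. In $r^S=a^SI^S$ we replace $I^S$ by $P_{S,S}(\xi)$ using~\eqref{eqIS}, then by $P_{S,S}(r)$ using~\eqref{eqStepOne}, and then by $e^{-D_S(r)}$ using~\eqref{eqExp}. This gives
\begin{equation}\label{eqStepTwo}
\big|\E[(r^S-\pi^S)\Phi Y^{m-1}]\big|\le\Delta .
\end{equation}

Suppose that, up to $O(1/n)$, the slow function $Y$ is a combination of terms $(r^S-\pi^S)\Phi$ and $(\xi_e-\pi_e)\Phi$ with bounded total coefficient. Then $\E Y^m\le\Delta$, so $(\E Y^m)^{1/m}\le\theta^{3/2}n^{o(1)}$. Since $m$ is arbitrary, $|Y|\le\theta$ w.o.p. This proves (1) and (2).

For (3) put $X=(\xi-\pi)/n$. We claim that the entries of $nX^j$ are slow if the constant $j$ is large. By Lemma~\ref{lemSparse}(1), w.o.p.\ $X$ has absolute row sums $O(1)$ and $X^{L_0}$ has entries $O(1/n)$. Adding $T$ changes $X$ by $E_1+E_2$, where $E_1$ has absolute row sums at most $|T|/d$ and $E_2$ has entries at most $\theta^3n^{-1+o(1)}$. Expand $(X+E_1+E_2)^j-X^j$ into words. A word containing $E_2$, or $L_0$ consecutive letters $X$, has entries at most $\theta^3n^{-1+o(1)}$. Any other word contains at least $j/L_0-1$ letters $E_1$, so its entries are at most $n^{-2}$. This proves the claim. We may therefore take
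\[
Y=\tr X^{2j}=n^{-2}\sum_{u,v}(\xi-\pi)_{uv}\,(nX^{2j-1})_{uv},
\]
and conclude that $\|X\|_\op^{2j}\le\theta$ w.o.p.
\end{proof}

Approximate solutions of these equations are close to block matrices. Indeed, for bounded matrices $z,z'$ we have
\begin{equation}\label{eqCutL2}
\|D(z)-D(z')\|_2^2=O(\|z-z'\|_\square).
\end{equation}
To see this, expand the square. Each inner product is a sum of densities of simple graphs, obtained by gluing two graphs of the form $H-ab$ at their roots, so the counting lemma applies. If $z'$ is a block matrix then so is $D(z')$. The weak regularity lemma now gives the following.

\begin{lemma}\label{lemBlocks}
For each $\eps>0$ there is $K_0$ such that any array with $\pi=c\exp(-D(\pi)+o(1))$ is within $\eps$, in $\|\cdot\|_2$, of a block matrix with at most $K_0$ classes.
\end{lemma}

\section{Overview of the algorithm}\label{secOverview}

\subsection{Frames and local measures}

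A \emph{frame} is a list $\mathcal V=(V_1,\dots,V_K)$ of subsets of $[n]$. The sets in certain designated positions are called \emph{classes}, and they partition $[n]$; empty sets are allowed. A \emph{block matrix} now means a symmetric matrix that is constant on products of classes. Define
\[
(\Lambda z)_{v,j}=\frac1n\sum_{u\in V_j}z_{uv},\qquad
(\Lambda^*t)_{uv}=\sum_j\big(t_{u,j}\mathbf 1_{v\in V_j}+t_{v,j}\mathbf 1_{u\in V_j}\big).
\]
Thus $d(\Lambda\xi)_{v,j}$ is the number of neighbours of $v$ in $V_j$. We write $t\cdot t'=\sum_{v,j}t_{v,j}t'_{v,j}$ and $|t|^2=t\cdot t$, so that $\langle z,\Lambda^*t\rangle=\frac2n\Lambda z\cdot t$.

Let $C_1$ be a constant with $w_ee^{D_e(w)+3}\le C_1$ whenever $0\le w\le4C_0$. We shall choose a small $\delta$ in terms of $C_1$, then a small $\delta'$ and a large $K$, and finally a large $B$. For $1\le i\le4$ let $\cW_i$ be the convex set of arrays with entries in $(0,iC_0]$ that are within $i\delta/4$ of a block matrix in $\|\cdot\|_2$.

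Let $\psi$ and $\phi$ be the convex functions that vanish at $0$ and satisfy
\[
\psi'(s)=\max(Bs,-1/K),\qquad \phi'(s)=\frac{C_1}{\delta'}\min\big(1,(s/\delta'-1)_+\big).
\]
We also use the convex function
\[
\exc(z)=\frac1{n\log n}\log\sum_{X,Y\subseteq[n]}\exp\Big(\frac{\log n}n\,z(X\times Y)\Big).
\]
It is nonnegative and lies within $2/\log n$ of $\max_{X,Y}n^{-2}z(X\times Y)$.

For $w\in\cW_4$ put $\bar a=we^{D(w)}$ and $t=\Lambda(\xi-w)$. The \emph{local measure at $w$} is
\begin{equation}\label{eqLocal}
\nu_w(G)=\frac1{Z_w}(q\bar a)^G\exp\Big(-d\sum_{v,j}\psi(t_{v,j})-nd\,\phi\big(\exc(\xi-w)\big)\Big),\qquad G\in\cG .
\end{equation}
Let $\Omega_w$ be the set of $G\in\cG$ with $\|\xi-w\|_\op\le\delta'n/2$ and $\|t\|_\infty\le1/(2KB)$. For graphs in $\Omega_w$, and for graphs that differ from these in a small set, the exponent in~\eqref{eqLocal} is just $-Bd|t|^2/2$. Its behaviour elsewhere is chosen to eliminate competing phases.

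\begin{prop}\label{propLocal}
There is a constant $\rho>0$ such that the following hold for each fixed $A$.
\begin{enumerate}
\item For $w\in\cW_4$, the event $\Omega_w$ holds w.o.p.\ under $\nu_w$.
\item For $w\in\cW_4$, we can in polynomial time sample $\nu_w$ to within $n^{-A}$ in total variation, and estimate $\log Z_w$ to within $n^{-A}$ with failure probability $e^{-n}$.
\item For $w\in\cW_3$, there is a holomorphic function $\Psi$ of complex arrays $\zeta$ with $\|\zeta\|_\infty<\rho$ such that $|\Psi|\le n^2$ and, for real $\zeta$,
\[
\log Z_{we^\zeta}=\log Z_w+\Psi(\zeta)+O(n^{-A}).
\]
\item For $w\in\cW_4$, we have $\log Z_w=nd\big(\frac12\langle w,1\rangle+\frac{k-1}{2k}\langle w,D(w)\rangle+o(1)\big)$.
\end{enumerate}
\end{prop}

\subsection{Records}

In Section~\ref{secFrame} we describe a simple randomized procedure that takes a graph $G$ and returns a \emph{record} $(\mathcal V,y)$. Here $\mathcal V$ is a frame, and $y\in(d^{-1}\mathbb Z)^{[n]\times[K]}$ is a noisy copy of $\Lambda\xi$. Let $\ell_v=\{j:v\in V_j\}$ be the \emph{label} of $v$. The law of the record has the form
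\begin{equation}\label{eqRecord}
\Pr(\mathcal V,y\mid G)=\exp\Big(-\frac{Bd}2|\Lambda\xi-y|^2\Big)\prod_v\chi(\ell_v,y_v),
\end{equation}
where $\chi$ is an explicit function with values in $[0,1]$. We match a record with a local measure by solving
\begin{equation}\label{eqFixed}
\log(w/c)+D(w)+B\Lambda^*(\Lambda w-y)=0 .
\end{equation}

\begin{lemma}\label{lemSolve}
The left side of~\eqref{eqFixed} is the gradient of a strongly convex function on $\cW_4$. In particular there is at most one solution $w(y)\in\cW_4$. Moreover, there is a constant $\rho'>0$ with the following property. Suppose that at $w^0\in\cW_3$ and a real $y^0$ the left side has sup norm $\kappa<\rho'$. Then on the complex polydisc $\|y-y^0\|_\infty<\rho'$ there is a holomorphic solution $w^0e^{\zeta(y)}$, real for real $y$, with $\|\zeta(y)\|_\infty=O(\kappa+\|y-y^0\|_\infty)$.
\end{lemma}

\begin{prop}\label{propFrame}
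The constant $K$ and the procedure can be chosen so that the following holds for any fixed $B$. W.o.p.\ $G\sim\mu_{\cG,p}$ is such that, with conditional probability at least $1/2$, its record satisfies
\begin{equation}\label{eqInformative}
\pi(G)\in\cW_1,\qquad\|y-\Lambda\pi(G)\|_\infty=O(\theta),\qquad\|y-\Lambda\xi\|_\infty\le\theta .
\end{equation}
\end{prop}

\subsection{Proof of Theorem~\ref{thmGeneral}}\label{secMainProof}

As $A$ is arbitrary, it is enough to achieve error $O(n^{-A})$. Partition $[-1,2C_0]^K$ into equal cubes, called \emph{cells}, of side $\eps$. For now $\eps$ is a small constant. A \emph{box} is the set of records obtained by prescribing, for each $v$, the label $\ell_v$ and the cell containing $y_v$. A box is \emph{good} if at its centre $y^0$ equation~\eqref{eqFixed} has a solution in $\cW_3$. By Lemma~\ref{lemSolve}, $w(y)$ then exists throughout the box, and convex programming tests goodness and finds $w(y)$ in polynomial time.

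Call a record \emph{valid for $G$} if it lies in a good box and $G\in\Omega_{w(y)}$. Let $\alpha(G)$ be the probability that the record of $G$ is valid. Suppose that~\eqref{eqInformative} and parts (1) and (3) of Proposition~\ref{propBP} hold. Lemma~\ref{lemSolve}, applied with $w^0=\pi(G)$, shows that
\begin{equation}\label{eqClose}
w(y)=\pi(G)e^{O(\theta)}
\end{equation}
and that the solution at the centre of the box lies in $\cW_2$. So the record is valid. Hence $\alpha(G)\ge1/2$ w.o.p. All the defining inequalities hold here with room to spare, as they will in the proof of Proposition~\ref{propLocal}(1), so we ignore rounding errors in the tests.

\smallskip\noindent\emph{The weight of a record.}
Let $w=w(y)$. By~\eqref{eqFixed} we have $\bar a=c\exp(-B\Lambda^*(\Lambda w-y))$. Expanding the square gives
\[
\lam^{|G|}e^{-\frac{Bd}2|\Lambda\xi-y|^2}=e^{\frac{Bd}2(|\Lambda w|^2-|y|^2)}\,(q\bar a)^Ge^{-\frac{Bd}2|t|^2}.
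\]
By Proposition~\ref{propLocal}(1), the sum of this over $G\in\Omega_w$ is $(1-n^{-\omega(1)})e^{\cF(\mathcal V,y)}$, where
\begin{equation}\label{eqF}
\cF(\mathcal V,y)=\frac{Bd}2\big(|\Lambda w(y)|^2-|y|^2\big)+\log Z_{w(y)} .
\end{equation}
The function $\cF$ is invariant under relabelling the vertices.

Fix a good box. By Lemma~\ref{lemSolve} and Proposition~\ref{propLocal}(3), $\cF(\mathcal V,y)-\cF(\mathcal V,y^0)$ is within $O(n^{-A})$ of a function of $y$ that is holomorphic and $O(n^2)$ on a polydisc of some constant radius $\rho''$ about $y^0$. Take $\eps\le\rho''/2$. By Cauchy's estimate, the Taylor polynomial of total degree $m$ approximates this function on the box to within
\begin{equation}\label{eqTaylor}
O\big(n^2(\eps/\rho'')^m\big).
\end{equation}
This is $O(n^{-A})$ for some $m=O(\log n)$. By averaging, we may assume that the polynomial is invariant under permutations of vertices with the same label and cell. Such a polynomial is a function of the power sums
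\[
\sum_{v\text{ with given label and cell}}y_v^{\,\beta},\qquad \beta\in\mathbb Z_{\ge0}^K,\quad|\beta|\le m .
\]
Call the list of all these sums the \emph{signature} of the record. We have shown that the signature determines whether the box is good, and that it then determines $\cF$ to within $O(n^{-A})$. The number of signatures is $\exp(O(m^{K+1}\log n))=\exp((\log n)^{O(1)})$.

\smallskip\noindent\emph{Sampling a record and a graph.}
Signatures are additive over vertices. Dynamic programming over the vertices therefore computes, for every signature, the sum of $\prod_v\chi(\ell_v,y_v)$ over the records having it. It also lets us sample such a record with probability proportional to this product. The time is polynomial in $n$ and the number of signatures. For each good signature, estimate $\cF$ at one of its records by Proposition~\ref{propLocal}(2). We can now sample a record from the good boxes with probability proportional to $e^{\cF}\prod_v\chi(\ell_v,y_v)$, and then sample $G$ from $\nu_{w(y)}$. Up to errors $O(n^{-A})$, the result has law $\lam^{|G|}\alpha(G)/Z'$, and we have computed the normalizing constant $Z'$.

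\smallskip\noindent\emph{Removing the bias.}
Estimate $\alpha(G)$ to within $n^{-A}$ by generating polynomially many records of $G$, and accept $G$ with probability $\min(1,1/(2\alpha(G)))$. Repeat up to $n$ times if necessary. Since $\alpha\ge1/2$ w.o.p.\ under $\mu_{\cG,p}$, the accepted graph has law within $O(n^{-A})$ of $\mu_{\cG,p}$. Each attempt succeeds with probability $Z(\lam)/(2Z')+O(n^{-A})\ge1/3$. Estimating this probability by repetition gives $Z(\lam)$, and hence $\mu_p(\cG)$.\qed

\section{Proofs for the local measures}\label{secLocal}

Throughout this section the frame is fixed.

\subsection{Stability}

The second derivative of the $H$-density has nonnegative entries, so any direction in which it is negative has a positive part. For this reason it is enough to penalize degrees that are too large.

\begin{lemma}\label{lemStable}
Let $\delta$ be small in terms of $C_1$, and let $B$ be large in terms of $C_1$ and $K$. Let $\mathsf D$ be an average of the maps $D'(z)$ over arrays $z$ with entries in $[0,C_1]$ that are within $2\delta$ of a block matrix. Let $b$ have entries in $(0,C_1]$, and let $\beta$ be either $\psi'$ or the function $s\mapsto Bs$. For a real array $g$ put
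\[
\varrho=g/b+\mathsf Dg+\Lambda^*\beta(\Lambda g).
\]
Then $\langle g,\varrho\rangle\ge\|g\|_2^2/(2C_1)$ and $\|g/b\|_\infty=O(\|\varrho\|_\infty)$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants that depend only on $H$ and $C_1$. Let $\hat z$ be a block matrix with entries in $[0,C_1]$ and $\|z-\hat z\|_2\le2\delta$. Put $Q_v=\sum_j((\Lambda g)_{v,j})_+^2$ and $Q=\frac1n\sum_vQ_v$.

The forms $\langle g,D'(z)g\rangle$ and $\langle g,D'(z)g\rangle_v$ are sums of $H$-densities in which two edges carry $g$ and the others carry $z$. Suppose first that these two edges meet at a vertex $a$, and condition on $X_a=v$. By Cauchy--Schwarz, replacing $z$ by $\hat z$ on the edges of $H-a$ costs at most $C\delta\|g\|_v^2$. What remains has the form $\sum_{i,j}\kappa_{ij}(\Lambda g)_{v,i}(\Lambda g)_{v,j}$, summed over classes, with $0\le\kappa_{ij}\le C$. Over the classes, the positive parts of the $(\Lambda g)_{v,i}$ sum to at most $\sqrt{KQ_v}$ and the negative parts sum to at most $\|g\|_v$. The term is therefore at least
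\[
-C\delta\|g\|_v^2-C\sqrt{KQ_v}\,\|g\|_v .
\]
If the two edges are disjoint, replace $z$ by $\hat z$ everywhere and use the sums of $g$ over products of classes. The same reasoning bounds the unconditioned term below by $-C\delta\|g\|_2^2-C\sqrt{KQ}\,\|g\|_2$. Finally, a term of $\langle g,D'(z)g\rangle_v$ in which the second edge avoids the vertex mapped to $v$ has size at most $C\|g\|_v\|g\|_2$. For suitable $\delta$ and $B$ we obtain
\[
\langle g,\mathsf Dg\rangle\ge-\frac{\|g\|_2^2}{2C_1}-BQ,\qquad
\langle g,\mathsf Dg\rangle_v\ge-\frac{\|g\|_v^2}{2C_1}-BQ_v-C\|g\|_v\|g\|_2 .
\]
Since $s\beta(s)\ge Bs_+^2$ and $|\beta(s)|\le B|s|$, we also have
\[
\langle g,\Lambda^*\beta(\Lambda g)\rangle\ge2BQ,\qquad
\langle g,\Lambda^*\beta(\Lambda g)\rangle_v\ge BQ_v-KB\|g\|_v\|g\|_2 .
\]
The inequalities on the left give the first assertion, and hence $\|g\|_2=O(\|\varrho\|_\infty)$. Those on the right then give $\max_v\|g\|_v=O(\|\varrho\|_\infty)$. Every entry of $\mathsf Dg$ and of $\Lambda^*\beta(\Lambda g)$ is $O(\max_v\|g\|_v)$, and the second assertion follows.
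\end{proof}

Define linear maps on arrays by
\[
Jz=D'(w)(wz),\qquad Mz=B\Lambda^*\Lambda(wz).
\]
Taking $b=w$ and $g=wz$ in the lemma shows that, for $w\in\cW_4$,
\begin{equation}\label{eqInverse}
\big\|(\Id+J+M)^{-1}\big\|_{\infty\to\infty}=O(1).
\end{equation}
By a Neumann series, the same bound holds at $we^\zeta$ for all complex $\zeta$ with $\|\zeta\|_\infty<\rho$, if the constant $\rho$ is small. We also take $\rho$ so small that $we^\zeta\in\cW_4$ whenever $w\in\cW_3$ and such a $\zeta$ is real.

\begin{proof}[Proof of Lemma~\ref{lemSolve}]
The left side of~\eqref{eqFixed} is the gradient, with respect to $\langle\cdot,\cdot\rangle$, of
\[
\langle w,\log(w/c)-1\rangle+\tfrac1k\langle w,D(w)\rangle+\tfrac Bn|\Lambda w-y|^2 .
\]
This function is strongly convex by Lemma~\ref{lemStable}. With $w=w^0e^\zeta$, the derivative of the left side in $\zeta$ is $\Id+J+M$. Its second derivative in $\zeta$ and its derivative in $y$ are bounded in the sup norm. By~\eqref{eqInverse}, the contraction mapping proof of the implicit function theorem applies with constants independent of $n$.
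\end{proof}

\subsection{Concentration}

The measure $\nu_w$ is regular: changing one pair changes $\log a_e$ by $O(\log n/d)$. Also $a_e\le e^2\bar a_e\le C_1$, because $\psi'\ge-1/K$ and $\exc$ is increasing. It is important that $C_1$ does not depend on $\delta$, $K$ or $B$. Put
\[
\bar r_e=\bar a_eI_e,\qquad s_e=D_e(\bar r)-D_e(w).
\]
We call the functions $t_{v,j}$ and $s_e$ \emph{deviations}. The next lemma contains Proposition~\ref{propLocal}(1).

\begin{lemma}\label{lemConc}
Let $w\in\cW_4$. Under $\nu_w$, w.o.p.\ every deviation is $O(\theta)$ and $\|\xi-w\|_\op=o(n)$.
\end{lemma}

\begin{proof}
Let $u_e\ge0$ be the derivative of $nd\,\phi(\exc(\xi-w))$ with respect to $x_e$. The array $u$ is $\phi'(\exc(\xi-w))$ times an average of arrays $\mathbf 1_{X\times Y}+\mathbf 1_{Y\times X}$. Put $g=\pi-w$. By Proposition~\ref{propBP}, w.o.p.\ $\|\xi-\pi\|_\op=o(n)$, $t=\Lambda g+O(\theta)$, and
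\begin{equation}\label{eqLocalBP}
\log(\pi/w)+D(\pi)-D(w)+\Lambda^*\psi'(\Lambda g)+u=O(\theta).
\end{equation}
We work on this event. Convexity of $\exc$ gives
\begin{equation}\label{eqPairing}
\langle u,g\rangle=\langle u,\xi-w\rangle+o(1)\ge2\phi'(\exc(\xi-w))\exc(\xi-w)-o(1)\ge-o(1).
\end{equation}
On the other hand $\pi\le C_1e^{-u}$, so $\langle u,g\rangle\le\langle u,\pi\rangle\le C_1$. By the definition of $\phi$ we must have $\exc(\xi-w)<2\delta'$. Thus $g(X\times Y)\le3\delta'n^2$ for all $X$ and $Y$.

We claim that, if $\delta'$ is small enough, then
\begin{equation}\label{eqMono}
\langle D(w)-D(\pi),\pi-w\rangle\le\delta^2/(2C_1).
\end{equation}
Given $\eps>0$, take a partition into $K'=K'(\eps)$ parts for which $\pi$ and $w$ are within $\eps$ of their block averages $\pi'$ and $w'$ in cut norm. Replacing $\pi,w$ by $\pi',w'$ changes the left side by $O(\eps)$. The array $(\pi'-w')_+$ has mean at most $3\delta'K'^2$, so replacing $\pi'$ by $\min(\pi',w')$ costs $O(\delta'K'^2)$. The expression is then nonpositive, since $D$ is increasing. Choosing $\eps$ and then $\delta'$ proves~\eqref{eqMono}.

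Write $\log(\pi/w)=g/b$, where $b$ lies between $\pi$ and $w$ and so $b\le C_1$. Pair~\eqref{eqLocalBP} with $g$ and use~\eqref{eqPairing} and~\eqref{eqMono}. This gives $\|g\|_2\le\delta$. Lemma~\ref{lemStable} therefore applies with $\mathsf Dg=D(\pi)-D(w)$ and $\varrho=-u+O(\theta)$. Its first assertion and~\eqref{eqPairing} give $\|g\|_2=o(1)$. Hence $\|\xi-w\|_\op=o(n)$, and so $u=0$. Its second assertion now gives $g=O(\theta)$. It follows that $t=O(\theta)$, that $a=\bar ae^{O(\theta)}$, and that $D(\bar r)=D(r)+O(\theta)=D(w)+O(\theta)$.
\end{proof}

\subsection{Expansion to all orders}

Expectations now refer to $\nu_w$. The Dirichlet form of the Glauber dynamics is
\[
\cE(f)=\E\sum_{e\in G}\big(f(G)-f(G\setminus e)\big)^2 .
\]

\begin{lemma}\label{lemExpansion}
Fix $A$, let $w^0\in\cW_4$, and let $\mathbb D=\{w^0e^\zeta:\zeta\text{ complex},\ \|\zeta\|_\infty<\rho\}$. There are holomorphic functions $m_e$ on $\mathbb D$ with $|m_e(w)-w_e|\le\theta n^{o(1)}$ such that, for all $w\in\mathbb D\cap\cW_4$ and all $f:\cG\to[-1,1]$,
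\[
\big|\E[(\xi_e-m_e(w))f]\big|\le n^{-A}+n^{O(1)}\cE(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $j_0$ with $\theta^{j_0}\le n^{-A-1}$. For functions $F,F'$ of $w$ and $G$, write $F\equiv F'$ if
\[
\big|\E[(F-F')f]\big|\le\theta^{j_0}n^{o(1)}+n^{O(1)}\cE(f)^{1/2}
\]
for all $w$ and $f$ as in the statement. Let $\cA_j$ consist of linear combinations, with total absolute coefficient $n^{o(1)}$, of terms
\begin{equation}\label{eqTerm}
\theta^lP\Phi,\qquad P\text{ tame},\quad\Phi\text{ a product of $i=O(1)$ deviations},\quad l\ge0,\quad i+l\ge j .
\end{equation}
All coefficients, including those of $P$, are to be holomorphic in $w$, with bounds that are uniform on $\mathbb D$. We write $F\equiv_jF'$ if $F-F'\equiv F''$ for some $F''\in\cA_j$. By Lemma~\ref{lemConc} and tameness, every element of $\cA_{j_0}$ is $\equiv0$. We will show that each term~\eqref{eqTerm} is $\equiv_{j+1}$ a holomorphic function of $w$ alone, of size at most $\theta^jn^{o(1)}$. Applying this $j_0$ times, starting from $\xi_e\in\cA_0$, proves the lemma.

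\smallskip\noindent\emph{Step 1: differences of deviations.}
Let $\eta$ be a deviation, let $S$ be small, and put $N(G)=\theta^{-3}(\eta(G\cup S)-\eta(G))$. We claim that multiplication by $N$ preserves the class of functions that are tame plus negligible. We have $|N|\le n^{O(1)}$ and $\xi^TN(G)=\xi^TN(G\cup T)$. So it suffices to show that, for every small $T$, the function $G\mapsto N(G\cup T)$ is tame plus negligible in the variables outside $T$. For $\eta=t_{v,j}$ this is immediate.

For $\eta=s_e$, each monomial of $D_e(\bar r)$ is a bounded multiple of $I^{S'}$ for some $S'$ with $|S'|<k$. Put $R=S\cup T\cup S'$. Each of $I^{S'}(G\cup T)$ and $I^{S'}(G\cup S\cup T)$ is either identically zero or a product as in Lemma~\ref{lemLinks}, with main term $P_{R,S'}$. Since $H$ has minimum degree at least two, it can be identically zero only if some pair of $S'$ has both ends in $V(S\cup T)$. The monomials for which this happens have total coefficient $O(\log n/n)$. For all others the two main terms cancel. This proves the claim.

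\smallskip\noindent\emph{Step 2: replacing $\xi$ by $\bar r$.}
Let $\Phi$ be a product of $i$ deviations and let $P=\sum c_S\xi^S$ be tame. Delete the monomials that contain a copy, since they vanish on $\cG$. By~\eqref{eqGNZ},
\[
\E[P\Phi f]=\sum_Sc_S\,\E\big[I_Sa_S\,\Phi(G\cup S)f(G\cup S)\big].
\]
We first replace $f(G\cup S)$ by $f(G)$, adding the pairs of $S$ one at a time. Let $\partial f(G)=\max_{e\in G}|f(G)-f(G\setminus e)|$. By~\eqref{eqGNZ} again, the step that reaches $S'\subseteq S$ costs at most $n^{O(1)}|c_S|\,\E[\xi^{S'}\partial f]$. If $G'\sim G(n,q)$ is independent of $G$, then $\xi^{S'}(G)\le\E_{G'}\xi^S(G\cup G')$. So the total cost is at most
\[
n^{O(1)}\E\big[P^+(G\cup G')\,\partial f(G)\big]\le n^{O(1)}\cE(f)^{1/2}+n^{-\omega(1)},
\]
by the last condition in the definition of tameness.

Put $\tau=B\Lambda^*t$. If $G\in\Omega_w$ and $I_S=1$, then $a_S=\bar a^S\exp(-\sum_{e\in S}\tau_e-\kappa_S)$, where $\kappa_S=O(|S|^2/d)$ depends on neither $G$ nor $w$. By Lemma~\ref{lemConc} we may replace the exponential by its Taylor polynomial of degree $j_0$. Next, in $\Phi(G\cup S)$ write each factor as $\eta(G)+\theta^3N(G)$ and expand. By Step~1 and~\eqref{eqIS}, every term that involves some $N$ lies in $\cA_{i+2}$, up to a negligible function. Finally, use~\eqref{eqIS} to replace $I_S$ by $I^S$. We obtain
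\begin{equation}\label{eqRuleOne}
P(\xi)\Phi\equiv_{i+2}\big(P(\bar r)-P'(\bar r)(\bar r\tau)\big)\Phi ,
\end{equation}
where $P'(z)(z')$ is the derivative of $P$ at $z$ in the direction $z'$.

\smallskip\noindent\emph{Step 3: replacing $\bar r$ by $w$.}
Let $S$ be small. Use~\eqref{eqIS} and then~\eqref{eqRuleOne} with $P=P_{S,S}$. By~\eqref{eqExp} we may replace $P_{S,S}$ by $e^{-D_S}$ in the result. Indeed, their difference can be truncated at degree $o(\log n)$ with negligible error, and its monomials in $\bar r$ are tame plus negligible. This gives
\[
\bar r^S\Phi\equiv_{i+2}\bar a^Se^{-D_S(\bar r)}\big(1+D_S'(\bar r)(\bar r\tau)\big)\Phi
\equiv_{i+2}w^S\Big(1-\sum_{e\in S}s_e+D'_S(\bar r)(\bar r\tau)\Big)\Phi ,
\]
where the second step uses $\bar ae^{-D(\bar r)}=we^{-s}$ and a Taylor expansion. In particular $\bar r^S\Phi\equiv_{i+1}w^S\Phi$. Apply this to the last term, which contains $i+1$ deviations; its monomials with repeated variables have total coefficient $n^{-1+o(1)}$ and can be dropped. We get
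\begin{equation}\label{eqRuleTwo}
\bar r^S\Phi\equiv_{i+2}w^S\Big(1+\sum_{e\in S}(J\tau-s)_e\Big)\Phi .
\end{equation}
Together, \eqref{eqRuleOne} and~\eqref{eqRuleTwo} imply
\begin{equation}\label{eqRuleThree}
P(\xi)\Phi\equiv_{i+1}P(w)\Phi .
\end{equation}

\smallskip\noindent\emph{Step 4: removing a deviation.}
Let $z=J\tau-s-\tau$. By~\eqref{eqRuleOne} and~\eqref{eqRuleTwo} we have $\xi_e\Phi\equiv_{i+2}w_e(1+z_e)\Phi$. Applying $\Lambda$ to this, and applying~\eqref{eqRuleTwo} to the monomials of $D_e(\bar r)$, gives, entry by entry,
\begin{equation}\label{eqLinear}
t\,\Phi\equiv_{i+2}\Lambda(wz)\,\Phi,\qquad \tau\,\Phi\equiv_{i+2}(Mz)\,\Phi,\qquad s\,\Phi\equiv_{i+2}\big(J(z+\tau)\big)\Phi .
\end{equation}
Substituting the last two relations into the definition of $z$ gives $((\Id+J+M)z)\Phi\equiv_{i+2}0$. The inverse in~\eqref{eqInverse} is holomorphic and bounded on $\mathbb D$, so $z\Phi\equiv_{i+2}0$. Now~\eqref{eqLinear} shows that $\eta\Phi\equiv_{i+2}0$ for every deviation $\eta$.

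Return to a term~\eqref{eqTerm}. By~\eqref{eqRuleThree} it is $\equiv_{j+1}\theta^lP(w)\Phi$. If $i=0$, this is a function of $w$ of the required size. If $i\ge1$, it is $\equiv_{j+1}0$ by Step~4.
\end{proof}

\subsection{Proof of Proposition~\ref{propLocal}}

Along a path $w_\sigma=we^{\sigma\zeta}$ in $\cW_4$ with $\|\zeta\|_\infty\le1$, let $\dot U_\sigma(G)$ be the derivative in $\sigma$ of the logarithm of the unnormalized weight in~\eqref{eqLocal}. We have $\dot U_\sigma=O(n^2)$ everywhere. On $\Omega_{w_\sigma}$,
\begin{equation}\label{eqScore}
\dot U_\sigma=q\sum_e\xi_e\big((\Id+J)\zeta\big)_e+Bd\,\Lambda(\xi-w_\sigma)\cdot\Lambda(w_\sigma\zeta),
\end{equation}
with $J$ taken at $w_\sigma$. This is an affine function of $\xi$ with total coefficient $O(nd)$. The derivative of $\log Z_{w_\sigma}$ is $\E_\sigma\dot U_\sigma$, where $\E_\sigma$ refers to $\nu_{w_\sigma}$. By Lemma~\ref{lemExpansion} with $f=1$, we may compute this to any polynomial accuracy by replacing $\xi_e$ with $m_e(w_\sigma)$ in~\eqref{eqScore}. The resulting expression is holomorphic in $\zeta$, and integrating it over $0\le\sigma\le1$ proves (3).

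Now take $\zeta=1$ and $-T\le\sigma\le0$, where $T=(A+3)\log n$. This path stays in $\cW_4$. At $\sigma=-T$, both the partition function and the probability of the empty graph are $1+O(n^{-A-1})$. Since $J1=(k-1)D(w_\sigma)$, we have
\[
\E_\sigma\dot U_\sigma=\tfrac{nd}2\big(\langle w_\sigma,1+(k-1)D(w_\sigma)\rangle+O(\theta n^{o(1)})\big).
\]
Integrating proves (4).

For (2), let $L_\sigma$ be the generator that deletes each edge at rate $1$ and adds $e$ at rate $qa_eI_e$. It is reversible for $\nu_{w_\sigma}$, with Dirichlet form $\cE_\sigma$. Let $L'_\sigma$ be the same generator with the term involving $\phi$ omitted from~\eqref{eqLocal}. Its rates are bounded and computable in polynomial time, and they agree with those of $L_\sigma$ on $\Omega_{w_\sigma}$. Start from the empty graph at time $-T$ and run the chain with generator $\kappa L'_\sigma$ until time $0$, where $\kappa$ is a large power of $n$.

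Given $f_0$ with $|f_0|\le1$, let $f_\sigma(G)$ be the expected final value of $f_0$ when the chain is at $G$ at time $\sigma$. Then $|f_\sigma|\le1$ and $\partial_\sigma f_\sigma=-\kappa L'_\sigma f_\sigma$. Since $\Omega_{w_\sigma}$ holds w.o.p.,
\begin{align*}
\tfrac{d}{d\sigma}\E_\sigma f_\sigma&=\operatorname{Cov}_\sigma(\dot U_\sigma,f_\sigma)\pm n^{-\omega(1)},\\
\tfrac{d}{d\sigma}\E_\sigma f_\sigma^2&=\operatorname{Cov}_\sigma(\dot U_\sigma,f_\sigma^2)+2\kappa\,\cE_\sigma(f_\sigma)\pm n^{-\omega(1)} .
\end{align*}
The second identity gives $\int\cE_\sigma(f_\sigma)\,d\sigma\le n^3/\kappa$. The first identity, \eqref{eqScore} and Lemma~\ref{lemExpansion} (with $A+4$ in place of $A$) then give
\[
|\E_0f_0-\E_{-T}f_{-T}|\le n^{-A-1}+n^{O(1)}\kappa^{-1/2},
\]
where the exponent does not depend on $\kappa$. So for large $\kappa$ the final state has law within $n^{-A}$ of $\nu_w$. To estimate $\log Z_w$, average~\eqref{eqScore} over polynomially many uniformly random times $\sigma\in[-T,0]$ and sufficiently accurate samples from $\nu_{w_\sigma}$, and multiply by $T$. Hoeffding's inequality completes the proof.\qed

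\section{Proof of Proposition~\ref{propFrame}}\label{secFrame}

To \emph{query} a set $V$ is to append it to the frame, as $V_j$ say, and to put $y_{v,j}=(\Lambda\xi)_{v,j}+N_{v,j}/d$ for every $v$. The $N_{v,j}$ are independent integers with $\Pr(N_{v,j}=i)\propto\exp(-Bi^2/(2d))$. They are sub-Gaussian with variance proxy $O(d)$.

Choose a constant $L>L_0$ so that $\kappa=n^{1/(2L)}$ satisfies $\kappa^{L_0}\le d^{1/4}$. A \emph{run} is the following randomized power iteration. Start with $m^0=0\in\mathbb R^n$. For $i=0,\dots,L-1$, each vertex $v$ independently draws a sign $\sigma^i_v$ whose mean is $m_v^i$ truncated to $[-1,1]$. We then query the two sets $\{\sigma^i=\pm1\}$, obtaining $y_{v,\pm}$, and put $m_v^{i+1}=\kappa(y_{v,+}-y_{v,-})$.

The procedure makes $K_1$ independent runs, where $K_1$ is a large constant. It rounds each final value $m^L_v$ to the nearest point of $K_1^{-1}\mathbb Z\cap[-K_1,K_1]$. The classes are the level sets of the resulting $K_1$-tuple, one for each possible value, and they are queried last. Thus $K$ depends only on $K_1$ and $L$. Each vertex chooses its memberships using only its own answers, so the record has a law of the form~\eqref{eqRecord}.

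\smallskip\noindent\emph{The answers are accurate.}
W.o.p.\ $\|y-\Lambda\xi\|_\infty\le\theta$ and $y\le2C_0$. Conditionally on a record with $y\le2C_0$, the law of $G$ is regular by~\eqref{eqRecord}, and the sets $V_j$ are fixed. Let $\pi'$ be the array of Section~\ref{secBP} for this conditional law. Proposition~\ref{propBP}(2) gives $\Lambda\xi=\Lambda\pi'+O(\theta)$ w.o.p. When $\|y-\Lambda\xi\|_\infty\le\theta$, the conditional law has $a_e=ce^{O(\theta)}$, and so $\pi'=\pi(G)e^{O(\theta)}$. Hence the last two conditions of~\eqref{eqInformative} hold w.o.p. By Markov's inequality, w.o.p.\ $G$ is such that they hold with conditional probability $1-o(1)$.

\smallskip\noindent\emph{A run computes a power of the adjacency matrix.}
Fix $G$ satisfying Lemma~\ref{lemSparse}(1) and parts (1) and (3) of Proposition~\ref{propBP}. The rows of $\sA^j$ have Euclidean norm $O(d^{-1/2})$ for $j\ge1$, and $O(n^{-1/2})$ for $j\ge L_0$. So the rows of $(\kappa\sA)^j$ have norm $n^{-\Omega(1)}$ for $1\le j<L$.

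Let $\zeta^i$ be $\sigma^i$ minus its conditional mean, and let $\eta^i$ be the noise in $y_+-y_-$ in round $i$. As long as no truncation has occurred,
\[
m^i=\sum_{j<i}(\kappa\sA)^{i-j}\zeta^j+\sum_{j<i}(\kappa\sA)^{i-j-1}\kappa\eta^j .
\]
Given the past, each of $\zeta^j$ and $\eta^j$ has independent centred sub-Gaussian entries. So w.o.p.\ every term on the right is $o(1)$ in the sup norm, except for the term with $i=L$ and $j=0$ in the first sum. By induction no truncation occurs, and
\[
m^L=\sqrt n\,b+o(1)\quad\text{entrywise, where }b=\sA^L\sigma^0 .
\]

\smallskip\noindent\emph{The classes capture $\pi$.}
Let $b_1,\dots,b_{K_1}$ be the vectors $b$ from the runs. They are independent, $\E bb^{\mathsf T}=\sA^{2L}$, and $\E(\sqrt nb_v)^4=O(1)$. Let $Q$ be the orthogonal projection of $\mathbb R^n$ whose kernel consists of the vectors that are constant on classes. With $\|\cdot\|_{\mathrm F}$ the Frobenius norm, Markov's inequality shows that, with probability at least $3/4$,
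\[
\Big\|\frac1{K_1}\sum_ib_ib_i^{\mathsf T}-\sA^{2L}\Big\|_{\mathrm F}^2=O(K_1^{-1}),\qquad \frac1{K_1}\sum_i|Qb_i|^2=O(K_1^{-2}).
\]
For the second bound, compare $\sqrt nb_i$ with the rounded values of $m^L$, and use the fourth moment to control the entries outside $[-K_1,K_1]$.

Put $\Pi=\pi/n$. Since $\|\sA-\Pi\|_\op=o(1)$, Jensen's inequality for the spectral measure of $\Pi^2$ gives
\[
\|Q\Pi\|_\op^{2L}\le\|Q\Pi^{2L}Q\|_\op=O(K_1^{-1/2}).
\]
By Lemma~\ref{lemBlocks} there is an orthogonal projection $R$ of rank at most $K_0=K_0(\delta)$ with $\|\Pi-\Pi R\|_{\mathrm F}\le\delta/16$. Hence $\|Q\Pi\|_{\mathrm F}\le\delta/16+\sqrt{K_0}\,\|Q\Pi\|_\op\le\delta/8$ if $K_1$ is large. The distance from $\pi$ to its block average is at most $2\|Q\Pi\|_{\mathrm F}\le\delta/4$. So $\pi\in\cW_1$.\qed

\section{Polynomial time}\label{secPoly}

\subsection{Proof of Theorem~\ref{thmStep}}

We regard arrays as graphons, so that $t(H,z)/\aut(H)=\frac1{2k}\langle z,D(z)\rangle$.

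\begin{lemma}\label{lemOptimal}
If $c=\Theta(1)$, then $\cB_c(\pi(G))\ge\max\cB_c-o(1)$ w.o.p.\ under $\mu_{\cG,p}$.
\end{lemma}

\begin{proof}
Consider a record in a good box with $\|y-\Lambda w(y)\|_\infty=O(\theta)$. By~\eqref{eqFixed}, \eqref{eqF} and Proposition~\ref{propLocal}(4), it has $\cF=nd(\cB_c(w(y))+o(1))$. The probability that this record is produced and is valid is at most $e^{\cF}/Z(\lam)$. There are $e^{O(n\log n)}$ such records. Formula~\eqref{eqBethe} is locally uniform in $c$, by monotonicity. So for fixed $\eps>0$, those with $\cB_c(w(y))\le\max\cB_c-\eps$ have total probability at most $e^{-\eps nd/2}$. Proposition~\ref{propFrame} and~\eqref{eqClose} complete the proof.
\end{proof}

We use the following form of Ax's theorem~\cite{Ax}. If $y_1,\dots,y_r$, with $r\ge1$, are holomorphic germs in one variable that are linearly independent over $\mathbb Q$ modulo constants, then $\C(y_1,\dots,y_r,e^{y_1},\dots,e^{y_r})$ has transcendence degree at least $r+1$ over $\C$.

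\begin{lemma}\label{lemAx}
For any polynomial map $P:\C^m\to\C^m$ and any $c>0$, the solutions of $x=c\exp(-P(x))$ are isolated.
\end{lemma}

\begin{proof}
Otherwise there is a non-constant holomorphic curve of solutions. Along it put $y_i=\log c-P_i(x)$, so that $x_i=e^{y_i}$. Let $y_1,\dots,y_r$ be a maximal subfamily that is independent over $\mathbb Q$ modulo constants. Then $r\ge1$. Every $x_i$, and hence every $y_i$, is algebraic over $\C(x_1,\dots,x_r)$. This contradicts Ax's theorem.
\end{proof}

In the next lemma, rows are measured in the normalized $\ell^2$ norm.

\begin{lemma}\label{lemClusters}
Under the hypothesis of Theorem~\ref{thmStep} there is a constant $K_2$ with the following property. Suppose that $n\ge K_2$, that $c$ is within $1/K_2$ of $\Sigma$, and that the array $\pi\le c$ satisfies $\|\log(\pi/c)+D(\pi)\|_\infty\le\theta$ and $\cB_c(\pi)\ge\max\cB_c-1/K_2$. Then the rows of $\pi$ are covered by $K_2$ balls of radius $n^{-1/K_2}$.
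\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $K_2\to\infty$. Along a subsequence, $c$ converges to some $c_*\in\Sigma$ and $\pi$ converges in cut distance to some $W$. The functional $\cB_c$ is upper semicontinuous~\cite{CV}, so $W$ maximizes $\cB_{c_*}$. It is therefore a step graphon, with $m$ parts of positive measure, say. There are partitions of $[n]$ into $m$ parts, with proportions tending to those of $W$, whose block matrices $W_n$ satisfy $\|\pi-W_n\|_\square\to0$. By~\eqref{eqCutL2}, $\pi$ is within $o(1)$ of $ce^{-D(W_n)}$ in $\|\cdot\|_2$. The latter is a block matrix on the same parts, so $\|\pi-W_n\|_2\to0$.

Row $v$ of $D(z)$ equals $P_z(f)$, where $f$ is row $v$ of $z$ and
\[
P_z(f)(u)=\frac1{\aut(H)}\sum_{(a,b)}\E\Big[\prod_{i\sim a,\,i\ne b}f(X_i)\prod_{ij\in E(H-a)}z_{X_iX_j}\ \Big|\ X_b=u\Big].
\]
For $f\in\C^n$ let $\bar f\in\C^m$ list its averages on the parts. Then $P_{W_n}(f)=P_n(\bar f)$ is constant on the parts, and the polynomial maps $P_n$ converge to some $P$. Put $E_n=P_\pi-P_{W_n}$. By Cauchy--Schwarz, on any bounded ball of $\ell^2$ the values of $E_n$ are $O(1)$ in the sup norm and $o(1)$ in $\ell^2$, and its Lipschitz constant in $\ell^2$ is $o(1)$.

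For $x$ in a fixed bounded domain of $\C^m$, the map $f\mapsto c\exp(-P_n(x)-E_n(f))$ is therefore a contraction of a large ball. Its fixed point $f_n(x)$ is holomorphic and $O(1)$-Lipschitz in $x$. Let $\Theta_n(x)$ be the vector of averages of $f_n(x)$, minus $x$. Then $\Theta_n$ converges locally uniformly to $\Theta(x)=c_*e^{-P(x)}-x$. Every row $f$ of $\pi$ is within $O(\theta)$ of $f_n(\bar f)$, and so $|\Theta_n(\bar f)|=O(\theta)$. By Lemma~\ref{lemAx}, $\bar f$ is within $o(1)$ of one of the finitely many zeros of $\Theta$ in $[0,c_*]^m$.

Near such a zero, $\Theta$ is a finite branched covering of a ball about the origin, of some degree $m_0$. By Rouch\'e's principle the same is true of $\Theta_n$, over a fixed ball (see~\cite{Chi}). For each coordinate $i$, consider the polynomial $\prod_{x\in\Theta_n^{-1}(y)}(X-x_i)$, with preimages counted with multiplicity. Its coefficients are bounded holomorphic functions of $y$, and hence are Lipschitz near $0$. Comparing $y=\Theta_n(\bar f)$ with $y=0$ gives
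\[
\prod_{x\in\Theta_n^{-1}(0)}|\bar f_i-x_i|=O(\theta).
\]
So the vectors $\bar f$, and with them the rows $f$, are covered by $O(1)$ balls of radius $n^{-\Omega(1)}$. This is a contradiction.
\end{proof}

To prove Theorem~\ref{thmStep}, enlarge $K_2$ so that $n^{-1/K_2}\ge\theta$, and run the algorithm of Section~\ref{secMainProof} with cells of side $\eps=\Theta(n^{-1/K_2})$. By Lemmas~\ref{lemOptimal} and~\ref{lemClusters}, w.o.p.\ $G$ is such that every record satisfying~\eqref{eqInformative} occupies at most $K_3$ cells, for a constant $K_3$. Add this requirement to the definition of a good box. We still have $\alpha(G)\ge1/2$ w.o.p. In~\eqref{eqTaylor} a constant degree $m$ is now enough. A signature then consists of $O(1)$ cells and $O(1)$ power sums, each with $n^{O(1)}$ possible values. So the running time is polynomial.\qed

\subsection{Proof of Theorem~\ref{thmCliques}}

If $H$ is an even cycle, then $t(H,W)\ge(\iint W)^k$, and strict concavity of the entropy term shows that every maximizer is constant. The same holds for any graph satisfying Sidorenko's inequality; this case was solved in~\cite{KP}. By Theorem~\ref{thmStep} it remains to prove the following.

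\begin{prop}
If $H$ is a clique or an odd cycle, then for every $c>0$ every maximizer $W$ of $\cB_c$ is a step graphon.
\end{prop}

\begin{proof}
Truncating a kernel at $c$ does not decrease $\cB_c$, and the entropy term has infinite slope at $0$. So $W$ satisfies the Euler--Lagrange equation $W=ce^{-D(W)}$ almost everywhere. Let $W_x=W(x,\cdot)$, and let $(\cdot,\cdot)$ denote the complex \emph{bilinear} pairing on $L^2$ spaces. For our graphs,
\[
D(W)(x,y)=(\varphi(W_x),\varphi(W_y))
\]
for a real polynomial map $\varphi$. For $K_h$ it is
\[
\varphi(f)(z_1,\dots,z_{h-2})=\frac1{\sqrt{(h-2)!}}\prod_if(z_i)\prod_{i<j}\sqrt{W(z_i,z_j)} ,
\]
and for an odd cycle it is $\varphi(f)=W^{(h-3)/2}f$, where powers of $W$ are operator powers. For $f,g\in L^2([0,1];\C)$ put
\[
\bW(f,g)=c\exp\big(-(\varphi(f),\varphi(g))\big).
\]

Let $\cS$ be the set of $f$ with $f(y)=\bW(f,W_y)$ for almost every $y$. The map that sends $f$ to the right side is holomorphic on $L^2$. It takes bounded sets to relatively compact sets, since the operator $\beta\mapsto(\beta,\varphi(W_\cdot))$ is Hilbert--Schmidt and is bounded into $L^\infty$. Hence closed bounded subsets of $\cS$ are compact. By the implicit function theorem, $\cS$ is locally an analytic subset of a finite-dimensional complex submanifold.

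Let $E\subseteq\cS$ be the support of the law of $W_x$ for uniform $x$. It is compact, and we must show that it is finite. For $f\in\cS$ put $\alpha(f)=\operatorname{Re}\varphi(f)$ and $u(f)=\log(2+\|f\|_\infty)$. Since $\|f\|_\infty=\max_{g\in E}|\bW(f,g)|$,
\begin{equation}\label{eqU}
u(f)\le C+\max_{g\in E}|(\alpha(f),\varphi(g))| .
\end{equation}
Here and below, constants may depend on $W$ and $c$.

\smallskip\noindent\emph{Symmetrization.}
Reweight $[0,1]$ by the density $1+\eps\omega$, where $\omega$ is bounded and has mean zero. This produces another graphon, so the coefficient of $\eps^2$ in $\cB_c$ is nonpositive. By the Euler--Lagrange equation, this says that
\begin{equation}\label{eqZykov}
\iint\omega(x)\omega(y)\,(\mathbf N-\bW)(W_x,W_y)\,dx\,dy\ge0 ,
\end{equation}
where $\mathbf N$ is the contribution of the non-adjacent pairs of vertices of $H$. For cliques $\mathbf N=0$. For cycles,
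\[
\mathbf N(f,g)=\frac12\sum_{j=2}^{h-2}(f,W^{j-2}g)\,(f,W^{h-j-2}g).
\]

The map $\Xi(f)=f^{\otimes2}\oplus\bigoplus_{j\ge0}\varphi(f)^{\otimes j}/\sqrt{j!}$ is holomorphic, with values in a Hilbert space. There is a bounded Hermitian form $\mathsf Q$ with $(\mathbf N-\bW)(f,\overline g)=\mathsf Q(\Xi(f),\Xi(g))$, where the bar now denotes complex conjugation. Fix $g_0\in E$, and let $\mathcal H$ be the closed span of the vectors $\Xi(g)-\Xi(g_0)$ with $g\in E$. By~\eqref{eqZykov}, $\mathsf Q$ is positive semidefinite on $\mathcal H$. Let
\[
\cS'=\{f\in\cS:\Xi(f)-\Xi(g_0)\in\mathcal H\}.
\]
This is a closed analytic subset of $\cS$. It contains $E$ and is invariant under conjugation.

Let $f\in\cS'$. Because $\bW(f,\overline f)>0$ and $|\bW(f,g_0)|\le\|f\|_\infty$, the value of $\mathsf Q$ at $\Xi(f)-\Xi(g_0)$ is at most $e^{Cu(f)}$. Cauchy--Schwarz on $\mathcal H$ then gives $|\bW(f,g)|\le e^{C(u(f)+u(g))}$ for all $f,g\in\cS'$. Taking logarithms, and averaging over $g$ and $\overline g$, we find
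\begin{equation}\label{eqGrowth}
(\alpha(f),\alpha(g))\ge-C\big(u(f)+u(g)\big)\qquad\text{for }f,g\in\cS' .
\end{equation}

\smallskip\noindent\emph{The maximum principle.}
Suppose that $E$ is infinite. Then $\cS'$ has an irreducible component $\cS_0$ of positive dimension. It is unbounded, since otherwise it would be compact and all linear functionals would be constant on it. Fix $f_0\in\cS_0$ and let $R>\|f_0\|_2$. By the maximum principle, every holomorphic function $F$ satisfies $|F(f_0)|\le\max|F|$, the maximum being over the compact set $\cS_0\cap\{\|f\|_2=R\}$. By the Hahn--Banach theorem, there is a probability measure $\omega_R$ on this set with $\int F\,d\omega_R=F(f_0)$ for all such $F$. In particular $\int\alpha\,d\omega_R=\alpha(f_0)$. Put $U=\int u\,d\omega_R$, so that $U\ge\log R$.

Under $\omega_R\otimes\omega_R$, the function $(\alpha(f),\alpha(g))$ has mean $\|\alpha(f_0)\|^2$. By~\eqref{eqGrowth}, its negative part has mean $O(U)$. So its absolute value has mean $O(U)$. Let $\beta$ be a real unit vector and let $s(f)$ be the sign of $(\alpha(f),\beta)$. Then
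\begin{equation}\label{eqRoot}
\Big(\int|(\alpha,\beta)|\,d\omega_R\Big)^2\le\Big\|\int s\alpha\,d\omega_R\Big\|^2\le\iint|(\alpha(f),\alpha(g))|\,d\omega_R\,d\omega_R=O(U).
\end{equation}

Finally, $E$ is covered by finitely many finite-dimensional holomorphic charts on which $\varphi$ has an absolutely convergent power series. Taking real and imaginary parts of the coefficients, we obtain real vectors $\beta_i$ with $\sum_i\|\beta_i\|<\infty$ such that
\[
\max_{g\in E}|(\alpha,\varphi(g))|\le\sum_i|(\alpha,\beta_i)|\qquad\text{for every real }\alpha .
\]
Integrating~\eqref{eqU} and using~\eqref{eqRoot} gives $U\le C+C\sqrt U$, with $C$ independent of $R$. For large $R$ this contradicts $U\ge\log R$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax. On Schanuel's conjectures. \emph{Ann. of Math.} 93 (1971), 252--268.

\bibitem{BMS} J. Balogh, R. Morris, and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.

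\bibitem{Bar} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem{BG} G. Borot and A. Guionnet. Asymptotic expansion of $\beta$ matrix models in the one-cut regime. \emph{Comm. Math. Phys.} 317 (2013), 447--483.

\bibitem{Cha} S. Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} 138 (2007), 305--321.

\bibitem{CV} S. Chatterjee and S. R. S. Varadhan. The large deviation principle for the Erd\H{o}s--R\'enyi random graph. \emph{European J. Combin.} 32 (2011), 1000--1017.

\bibitem{Chi} E. M. Chirka. \emph{Complex Analytic Sets}. Kluwer, 1989.

\bibitem{DP} C. Daskalakis and C. Papadimitriou. Sparse covers for sums of indicators. \emph{Probab. Theory Related Fields} 162 (2015), 679--705.

\bibitem{FK} A. Frieze and R. Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19 (1999), 175--220.

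\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman, and D. X. Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. In \emph{STOC 2025}.

\bibitem{JLR} S. Janson, T. {\L}uczak, and A. Ruci\'nski. An exponential bound for the probability of nonexistence of a specified subgraph in a random graph. In \emph{Random Graphs '87}, Wiley, 1990, 73--87.

\bibitem{JPPS} M. Jenssen, W. Perkins, A. Potukuchi, and M. Simkin. Sampling and counting triangle-free graphs near the critical density. Preprint, 2024. Extended abstract in \emph{FOCS 2024}.

\bibitem{JPPSlower} M. Jenssen, W. Perkins, A. Potukuchi, and M. Simkin. Lower tails for triangles inside the critical window. arXiv:2411.18563, 2024.

\bibitem{JPPSbp} M. Jenssen, W. Perkins, A. Potukuchi, and M. Simkin. Non-existence probabilities and lower tails in the critical regime via Belief Propagation. arXiv:2604.04652, 2026.

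\bibitem{JPPSrs} M. Jenssen, W. Perkins, A. Potukuchi, and M. Simkin. The replica symmetric solution for hypergraph independent sets in the critical regime. arXiv:2610.10433, 2026.

\bibitem{KLR} F. Koehler, H. Lee, and A. Risteski. Sampling approximately low-rank Ising models: MCMC meets variational methods. In \emph{COLT 2022}.

\bibitem{KP} M. Kwan and H. T. Pham. Nonlinear lower-tail large deviations at criticality. arXiv:2610.10233, 2026.

\bibitem{Lov} L. Lov\'asz. \emph{Large Networks and Graph Limits}. American Mathematical Society, 2012.

\bibitem{Luc} T. {\L}uczak. On triangle-free random graphs. \emph{Random Structures Algorithms} 16 (2000), 260--276.

\bibitem{NP} I. Narang and W. Perkins. The hard-core model on bipartite spectral expanders: counting and sampling at all fugacities. arXiv:2608.03848, 2026.

\bibitem{ST} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.} 201 (2015), 925--992.

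\end{thebibliography}

\end{document}
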